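\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ul}{\underline}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\head}[1]{\par\vspace*{3ex}\noindent{\bf #1}\par\nopagebreak\vspace*{1ex}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\Large Short characteristic vectors from theta divisors}
\vspace*{3ex}

\head{Introduction.}

We show that every indecomposable integral unimodular lattice
$L\subset\R^n$ has a characteristic vector $w$ with
$$
|w|^2\leqslant \frac{2n+1}{3}.
$$
Elkies' characterization of $\Z^n$ \cite{E1} is equivalent to the
existence of one with $|w|^2<n$ whenever $n>1$. The integer part of
our bound is attained by $\Z$ and by the shorter Leech lattice
$O_{23}$, whose shortest characteristic vectors have norms $1$ and $15$.
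The bound also holds for indecomposable integral lattices of any
discriminant.

Let $N_k$ be the supremum of the ranks $n$ of unimodular lattices that
have no vector of norm~1 and no characteristic vector of norm less than
$n-8k$. The theorem of \cite{E1} says that $N_0=0$. In \cite{E2} Elkies
proved $N_1=23$ and asked whether every $N_k$ is finite. Gaulter
\cite{G1,G2} obtained $N_2\leqslant89$ and $N_3\leqslant8388630$, and
Nebe and Venkov \cite{NV} proved $n\leqslant46$ for $k=2$ under the
further hypothesis that there are no vectors of norm~2. The recent
account \cite{BF} records no bound for $k\geqslant4$. We shall prove
$$
N_2=46,\qquad\hbox{and}\qquad
23k\leqslant N_k\leqslant\Bigl(24+\frac13\Bigr)k\quad\hbox{for all }k.
$$
The lower bound comes from $O_{23}^k$. One expects that it is the
truth, but we have not been able to prove this for $k\geqslant3$.

As in \cite{E1}, we apply the maximum principle to a quotient of theta
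series, but we keep the elliptic variable. The conclusion is that a
lattice without short characteristic vectors gives an abelian variety
whose theta divisor has a point of high multiplicity. Such
multiplicities are bounded by a theorem in the recent preprint of
Kr\"amer, Meng, Popa and Schreieder \cite{KMPS}. That theorem is the
one deep ingredient, and our upper bounds depend on it. Since theta
divisors may be unfamiliar to readers who work with lattices, we recall
the few facts that we need. For $k=2$ this method leaves the ranks
$47$, $48$ and $49$, which we exclude in the last section by counting
vectors of norm~3.

\head{Theta functions and their order of vanishing.}

Let $L\subset\R^n$ be an integral lattice, with dual $L^*$ and
discriminant $D=[L^*:L]$. A vector $w\in L^*$ is \ul{characteristic} if
$(v,w)\equiv|v|^2\bmod2$ for all $v\in L$. These vectors form a coset
of $2L^*$, and we write $\ell$ for their least norm. Their halves form
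the \ul{shadow} of $L$, which is a union of $D$ cosets $L+c$. Fix the
representatives $c$. For $t=x+iy$ in the upper half-plane $H$ and
$z\in\C^n$ put
\be
F_c(t,z):=\sum_{v\in L}(-1)^{|v|^2}
e^{\pi i|v+c|^2t+2\pi i(v+c,z)},
\label{Fdef}
\ee
where the inner product is extended bilinearly to $\C^n$. When $L$ is
unimodular there is just one such function.

Because $2c$ is characteristic, $|v+c|^2\equiv|c|^2\bmod2$ and
$(-1)^{|v|^2}=e^{2\pi i(v,c)}$ for $v\in L$. The first relation gives
\be
F_c(t+1,z)=e^{\pi i|c|^2}F_c(t,z).
\label{FT}
\ee
By the second,
$$
F_c(-1/t,z/t)=e^{-2\pi i|c|^2}\sum_{s\in L+c}
e^{-\pi i|s|^2/t+2\pi i(s,c+z/t)}.
$$
Poisson summation turns this into a sum over the whole shadow $L^*+c$.
Splitting that sum into cosets of $L$, we obtain
\be
F_c(-1/t,z/t)=(t/i)^{n/2}e^{\pi i(z,z)/t}\,
D^{-1/2}\sum_{c'}e^{-2\pi i(c,c')}F_{c'}(t,z).
\label{FS}
\ee
The matrix $\bigl(D^{-1/2}e^{-2\pi i(c,c')}\bigr)$ is unitary, by the
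orthogonality of the characters of $L^*/L$.

\vspace*{1ex}

{\bf Lemma.} {\sl For every $t\in H$, each $F_c(t,z)$ vanishes at
$z=0$ to order at least $(3\ell-n)/2$.}

{\sl Proof}\/: Expand the $F_c$ in homogeneous polynomials in $z$. Let
$m$ be the least degree that occurs for some $c$ and some $t$. Evaluate
the terms of degree $m$ at a fixed $z$, chosen so that the resulting
holomorphic map $f:H\to\C^D$ is not identically zero. The factor
$e^{\pi i(z,z)/t}$ does not affect terms of lowest degree, so
(\ref{FT}) and (\ref{FS}) give
$$
\|f(t+1)\|=\|f(t)\|,\qquad \|f(-1/t)\|=|t|^{m+n/2}\|f(t)\|.
$$
Dedekind's function
$\eta(t)=e^{\pi it/12}\prod_{j\geqslant1}(1-e^{2\pi ijt})$ has no zeros
in $H$, and satisfies $|\eta(t+1)|=|\eta(t)|$ and
$|\eta(-1/t)|=|t|^{1/2}|\eta(t)|$. Hence
$$
R(t):=\|f(t)/\eta(t)^{n+2m}\|
$$
is invariant under ${\rm PSL}_2(\Z)$. Every $|v+c|^2$ in (\ref{Fdef}) is
at least $\ell/4$, so
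$$
R(t)\ll e^{-\pi y(3\ell-n-2m)/12}
$$
as $y\to\infty$, uniformly in $x$. If $3\ell>n+2m$, then $R$ tends to
zero at the cusp, and so attains a positive maximum in $H$. But $R$ is
the norm of a holomorphic map, so it is then constant, which is a
contradiction. Thus $2m\geqslant3\ell-n$.~~QED

\vspace*{1ex}

The modularity of a leading Taylor coefficient is a standard device in
the theory of Jacobi forms \cite[\S3]{EZ}. What the Lemma requires in
order to be useful is an upper bound on the order of vanishing, and
this comes from geometry.

\head{Abelian varieties and theta divisors.}

We refer to \cite{BL} for the following facts. A \ul{polarization} of a
complex torus $A=\C^g/\Lambda$ is a positive definite Hermitian form
whose imaginary part is integral on $\Lambda$. The line bundles on $A$
belonging to this form are translates of one another. The dimension of
the space of sections of each is the absolute value of the Pfaffian of
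the imaginary part on $\Lambda$, which we call the \ul{degree}. The
polarization is \ul{principal} if its degree is~1. The zeros of a
nonzero section then form the \ul{theta} \ul{divisor} $\Theta$, which
is unique up to translation. We call $(A,\Theta)$ \ul{indecomposable}
if it is not a product of principally polarized tori of smaller
dimension. This means that $0$ and $1$ are the only $\C$-linear
orthogonal projections of $\C^g$ that map $\Lambda$ into itself, and
it is equivalent to the irreducibility of $\Theta$.

Koll\'ar \cite{Ko} showed that every point of $\Theta$ has multiplicity
at most $g$. Smith and Varley \cite{SV} showed that $g$ is attained
only on products of elliptic curves. For indecomposable $(A,\Theta)$ it
was conjectured that the bound given by Clifford's theorem for
Jacobians holds in general (see \cite{Gr}). Musta\c{t}\u{a} and Popa
\cite{MP} proved this when $\Theta$ has isolated singularities, and
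the general case is due to Kr\"amer, Meng, Popa and Schreieder:

\vspace*{1ex}

{\bf Multiplicity Theorem} \cite{KMPS}. {\sl If $(A,\Theta)$ is an
indecomposable principally polarized complex abelian variety of
dimension $g$, then every point of $\Theta$ has multiplicity at most
$(g+1)/2$.}

\vspace*{1ex}

To apply this to $L$, let $\Lambda_t=L+tL\subset\C^n$ and
$A_t=\C^n/\Lambda_t$. At the pair of vectors $a+tb$, $a'+tb'$, the
Hermitian form $(z,\overline{z'})/y$ has imaginary part
\be
(b,a')-(a,b').
\label{alt}
\ee
It is therefore a polarization of $A_t$ of degree $D$. For $v\in L$ we
read off from (\ref{Fdef}) that
\begin{align*}
F_c(t,z+v)&=(-1)^{|v|^2}F_c(t,z),\\
F_c(t,z+tv)&=(-1)^{|v|^2}e^{-\pi i|v|^2t-2\pi i(v,z)}F_c(t,z).
\end{align*}
So all the $F_c$ are sections of one line bundle $M_t$ belonging to this
polarization. They involve disjoint sets of exponentials and there are
$D$ of them, so they form a basis of its sections.

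We shall take $t$ transcendental. Then a complex number $\alpha$ with
$\alpha(\Q+\Q t)\subseteq\Q+\Q t$ is rational. If $t'$ is algebraically
independent of $t$, then $\alpha(\Q+\Q t)\subseteq\Q+\Q t'$ forces
$\alpha=0$. Applying these remarks to matrix entries with respect to a
basis of $L$, we see that a $\C$-linear map of $\C^n$ is real if it
preserves $\Q\Lambda_t$, and is zero if it takes $\Q\Lambda_t$ into
$\Q\Lambda_{t'}$.

\head{Short characteristic vectors.}

A lattice is \ul{indecomposable} if it is not the orthogonal sum of two
nonzero lattices. The two preceding sections combine to give:

\vspace*{1ex}

{\bf Theorem 1.} {\sl Every indecomposable integral lattice
$L\subset\R^n$ has a characteristic vector of norm at most $(2n+1)/3$.
If $L$ is not unimodular, it has one of norm at most $2n/3$.}

{\sl Proof}\/: Suppose first that $L$ is unimodular, and take $t\in H$
transcendental. Then $A_t$ is principally polarized, and its theta
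divisor is the zero divisor of the single function $F_c(t,\cdot)$. Let
$e$ be a $\C$-linear orthogonal projection preserving $\Lambda_t$. We
have just seen that $e$ is real, so it preserves
$\Lambda_t\cap\R^n=L$. Thus $L$ is the orthogonal sum of $eL$ and
$(1-e)L$, and $e$ is $0$ or $1$. Hence $A_t$ is indecomposable. The
Lemma and the Multiplicity Theorem now give
$$
\frac{3\ell-n}{2}\leqslant\frac{n+1}{2},
$$
which is our claim.

Now let $D>1$, and take $t,t'\in H$ algebraically independent. We glue
$A_t$ to $A_{t'}$ by means of the lattice
$$
\Lambda:=\{(a+tb,\,a'+t'b'):\ a,b,a',b'\in L^*,\ \ a-a'\in L,\ \
b+b'\in L\}\subset\C^{2n}.
$$
It contains $\Lambda_t\times\Lambda_{t'}$ with index $D^2$, and the sum
of the two forms (\ref{alt}) is integral on it. So $B=\C^{2n}/\Lambda$
is principally polarized. A $\C$-linear orthogonal projection
preserving $\Lambda$ has the form $e_1\oplus e_2$ with $e_1,e_2$ real.
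Each $e_i$ preserves $L$, which is the intersection of $\Lambda$ with
the corresponding copy of $\R^n$, so each is $0$ or $1$. They are
equal, because for $a\in L^*$ outside $L$ the lattice $\Lambda$
contains $(a,a)$ but neither $(a,0)$ nor $(0,a)$. Hence $B$ is
indecomposable.

Pull back its theta divisor along the unramified covering
$A_t\times A_{t'}\to B$. After a translation we obtain the divisor of a
section of $M_t\boxtimes M_{t'}$, that is, of a linear combination of
the products $F_c(t,z)F_{c'}(t',z')$. By the Lemma this vanishes at the
origin to order at least $2m$, where $m=\lceil(3\ell-n)/2\rceil$. The
Multiplicity Theorem gives $2m\leqslant(2n+1)/2$. Since $m$ is an
integer, $2m\leqslant n$, and so $3\ell\leqslant2n$.~~QED

\vspace*{1ex}

For unimodular $L$ we have $\ell\equiv n\bmod8$ (see \cite{E1}). Call
the integer $k=(n-\ell)/8$ the \ul{defect} of $L$; it is additive in
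orthogonal sums. Theorem~1 says that
\be
n\leqslant24k+1\quad\hbox{if $L$ is indecomposable.}
\label{24k}
\ee
In particular every indecomposable unimodular lattice other than $\Z$
has positive defect, which is the theorem of \cite{E1}.

\head{Lattices of defect 2.}

{\bf Theorem 2.} {\sl Let $L\subset\R^n$ be a unimodular integral
lattice with no vector of norm~$1$ and no characteristic vector of norm
less than $n-16$. Then $n\leqslant46$. Equality holds for
$O_{23}\oplus O_{23}$.}

{\sl Proof}\/: Suppose $n\geqslant47$. Every nonzero summand of $L$ has
positive defect, and $N_1=23$ by \cite{E2}. So $L$ is indecomposable of
defect~2, and (\ref{24k}) gives $n\leqslant49$. Nebe and Venkov
\cite{NV} proved that a unimodular lattice of defect~2 and minimal norm
at least~3 has rank at most~46. Hence $L$ has \ul{roots}, that is,
vectors of norm~2.

We use the standard facts on root systems and their minuscule weights
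\cite{Bo}. The roots of $L$ fall into irreducible systems $R_j$ of
types $A,D,E$. Let $R_j$ have $\nu_j$ roots and Coxeter number $h_j$,
so that its rank is $\nu_j/h_j$. Put $\nu=\sum\nu_j$, and number the
systems so that $h:=h_1$ is the largest $h_j$. If $v_j$ is the
projection of $v$ to the span of $R_j$, then
\be
\sum_{\gamma\in R_j}(\gamma,v)^2=2h_j|v_j|^2.
\label{cox}
\ee
A vector of norm~3 has inner product $0$ or $\pm1$ with every root,
since $L$ has no vector of norm~1. For a root $r\in R_1$, let $\xi$ be
the number of $v\in L$ with $|v|^2=3$ and $(v,r)=1$. We compute $\xi$
from theta series, and then show that it is too large.

Let $q=e^{\pi it}$, let $\theta_2,\theta_3,\theta_4$ be Jacobi's theta
constants, and put
$$
u:=\frac{\theta_2^4\theta_4^4}{16\,\theta_3^8}=q-24q^2+300q^3-\cdots,
\qquad \phi:=\theta_4^4-\theta_2^4=1-24q+\cdots.
$$
With $P(v)=(v,r)^2-2|v|^2/n$, which is harmonic, both
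$$
\theta_3^{-n}\sum_{v\in L}q^{|v|^2}\qquad\hbox{and}\qquad
\theta_3^{-n}\phi^{-1}\sum_{v\in L}P(v)q^{|v|^2}
$$
are polynomials in $u$ of degree at most~2 (cf.\ \cite{E2,NV}). Indeed,
they are invariant under $t\mapsto t+2$ and $t\mapsto-1/t$. They are
holomorphic at $i\infty$ and in $H$, because the zeros of $\phi$ are
simple and form the orbit of $i$, where the second sum vanishes by its
functional equation. At the remaining cusp $u$ has a simple pole, while
the two sums become sums over the shadow, so that the quotients have
poles of order at most the defect.

Since there are no vectors of norm~1, the two polynomials are
$$
1-2nu+\bigl(\nu+2n(n-23)\bigr)u^2\qquad\hbox{and}\qquad(4h-4\nu/n)u^2.
$$
The coefficients of $q^3$ show that $L$ has
$\frac43n(n^2-69n+1208)+(2n-48)\nu$ vectors of norm~3, and that the sum
of $P$ over them is $(2n-72)(4h-4\nu/n)$. The sum of $(v,r)^2$ over
them is $2\xi$. Therefore
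\be
\xi=4(n^2-69n+1208)+2\nu+(4n-144)h\ \geqslant\ 696+2\nu+44h.
\label{xi}
\ee

For the upper bound we use the positivity of the Gegenbauer polynomials
of degrees 1 and~3 \cite{DGS}. If $\sigma$ runs over the inner products
of all ordered pairs from a finite set of vectors of norm $\rho$ in
$\R^{n-2}$, then $\sum\sigma\geqslant0$ and
$\sum(\sigma^3-3\rho^2\sigma/n)\geqslant0$. Hence
\be
\sum(\sigma^3-\beta\sigma)\geqslant0\quad\hbox{whenever }
\beta\leqslant3\rho^2/n.
\label{geg}
\ee

\vspace*{1ex}

{\sl First case: $h\geqslant3$.} Choose $r,r'\in R_1$ with $(r,r')=1$;
in types $A$ and $D$ take $e_1-e_2$ and $e_1-e_3$ in the usual
coordinates. Let $W$ be the set of $v$ of norm~3 with $(v,r)=(v,r')=1$.
For a vector of norm~3 with $(v,r)=1$ we have $(v,r')=0$ or~$1$, and
$v\mapsto r-v$ exchanges the two possibilities. So $|W|=\xi/2$.

The projections of $W$ orthogonal to $r$ and $r'$ have norm $7/3$ and
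inner products $\sigma=s-2/3$, where $s=(v,v')\in\{3,2,1,0,-1\}$.
Because $n\leqslant49$, we may take $\beta=1/3$ in (\ref{geg}). Now
$$
\sigma^3-\frac{\sigma}{3}+\frac{2}{27}=s(s-1)^2
$$
takes the values $12,2,0,0,-4$. Hence there is some $v\in W$ with
\be
\xi/2\leqslant162+27\delta_+-54\delta_-,
\label{W}
\ee
where $\delta_+$ and $\delta_-$ count the $v'\in W$ with $(v,v')=2$ and
$(v,v')=-1$ respectively. Via $\gamma=v-v'$, the number $\delta_+$
counts the roots orthogonal to $r,r'$ with $(\gamma,v)=1$. Via
$\gamma=r+r'-v-v'$, the number $\delta_-$ counts the roots with
$(\gamma,r)=(\gamma,r')=1$ and $(\gamma,v)=0$.

Put $x_j=|v_j|^2$, so that $\sum x_j\leqslant3$ and $x_1\geqslant2/3$.
By (\ref{cox}) exactly $\sum h_jx_j$ roots have inner product~1 with
$v$. Among them are the following, which are all distinct: the root
$r$; one from each of the $h-2$ pairs of roots with sum $r$; the roots
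counted by $\delta_+$; and $r'-\gamma$ for each $\gamma$ counted by
$\delta_-$. So $\delta_+\leqslant\sum h_jx_j-(h-1)-\delta_-$. Together
with (\ref{xi}) and (\ref{W}) this gives
\be
\sum_jg_j\geqslant49h+159+81\delta_-,\qquad\hbox{where }
g_j:=27h_jx_j-\nu_j.
\label{g}
\ee

Each $v_j$ is zero or a minuscule weight, so the nonzero values of
$x_j$ are those in the table below, with $h_j$ in place of $h$. (There
are none for $E_8$.) In every case $\nu_j\geqslant4(h_j-1)x_j$, whence
\be
g_j\leqslant(23h_j+4)x_j.
\label{gj}
\ee
If $h\geqslant11$ and $j\neq1$, we even have $g_j\leqslant23hx_j$. This
follows from (\ref{gj}) when $h_j<h$. When $h_j=h$ it says that $R_j$
has rank at least $4x_j$, which always holds in types $D$ and $E$, and
holds in type $A$ because $x_j\leqslant7/3$. Thus
$\sum_{j\neq1}g_j\leqslant23h(3-x_1)+\varepsilon$, where
$\varepsilon=10$ for $h\leqslant10$ and $\varepsilon=0$ for
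$h\geqslant11$. So (\ref{g}) implies
\be
G:=\nu_1-4hx_1+81\delta_--20h+159\ \leqslant\ \varepsilon.
\label{G}
\ee
The possibilities are as follows, where $d=h-2i$:
$$
\begin{array}{c|ccccc}
R_1&h&\nu_1&x_1&\delta_-&G\\ \hline
A_{h-1}&h&h(h-1)&i(h-i)/h&i-1&d(d-21)+39i+78\\
D_m&2m-2&mh&m/4&m-3&41m-44\\
D_m&2m-2&mh&1&1&(h-16)(h-30)/2\\
E_6&12&72&4/3&3&170\\
E_7&18&126&3/2&5&222
\end{array}
$$
To check $\delta_-$, note that $h-3$ roots satisfy
$(\gamma,r)=(\gamma,r')=1$, and each has $(\gamma,v)=0$ or $1$. In type
$A$ they are the $e_1-e_l$ with $l>3$, and $v_1$ is the projection of a
sum of $i\geqslant1$ of the $e_l$, including $e_1$ but not $e_2,e_3$.
In type $D$ they are $-e_2-e_3$ and the $e_1\pm e_l$ with $l>3$. In
type $E$ their sum is $(h-3)(r+r')/3$, being fixed by the Weyl group of
the system $A_2^2$ or $A_5$ orthogonal to $r,r'$; so there
$\delta_-=(h-3)/3$.

In the first row $G\geqslant7$ always, and $G\geqslant13$ if
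$h\leqslant10$, since then $d\leqslant8$. Thus (\ref{G}) fails in every
row, except for the third with $h\geqslant16$. In that case
$\sum_{j\neq1}x_j\leqslant2$, and (\ref{g}) reads
\be
\sum_{j\neq1}g_j\geqslant\frac{h^2}{2}+23h+240.
\label{D}
\ee
The right side is $736$ for $h=16$ and at least $816$ for
$h\geqslant18$. Let $j\neq1$. If $R_j=E_7$, which requires
$h\geqslant18$, then $g_j\leqslant402x_j$. Otherwise
$g_j\leqslant365x_j$. This follows from (\ref{gj}) if $h_j\leqslant15$.
If $h_j\geqslant16$ and $x_j\leqslant2$, the table shows that
$\nu_j\geqslant h_j^2x_j/2$, and $27h_j-h_j^2/2<365$. So the left side
of (\ref{D}) is at most $730$ for $h=16$, and at most $804$ in general.
This disposes of the first case.

\vspace*{1ex}

{\sl Second case: $h=2$.} Now any two roots are proportional or
orthogonal. We adapt the method of derived sets used to bound
equiangular lines \cite{GY}. Let $X$ consist of the $\xi$ vectors
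$v-r/2$ with $|v|^2=3$ and $(v,r)=1$. Then $X=-X$, its vectors have
norm $5/2$, and their inner products lie in $\Z+1/2$. For $a\in X$ let
$\delta(a)$ be the number of roots $\gamma$ with $(\gamma,a)=1$. These
roots are orthogonal to $r$ and to each other, so $\delta(a)\leqslant5$.
Via $b=a-\gamma$ they correspond to the $b\in X$ with $(a,b)=3/2$. Hence
$$
Y_a:=\{b\in X:(a,b)=1/2\}
$$
has $\xi/2-1-\delta(a)$ elements.

The projections of $Y_a$ orthogonal to $a$ lie in a space of dimension
$n-2$ and have norm $12/5$. So (\ref{geg}) applies with $\beta=7/25$.
Their inner products lie among $12/5,\,7/5,\,2/5,\,-3/5,\,-8/5$, at
which
$$
1+\frac{125}{6}\Bigl(\sigma^3-\frac{7\sigma}{25}\Bigr)
$$
takes the values $275,50,0,0,-75$. For $b\in Y_a$, let $\delta(a,b)$ be
the number of roots with $(\gamma,a)=(\gamma,b)=1$. The value $-75$
occurs at the pairs $(b,\gamma-b)$ for these roots. The value $50$
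occurs at the pairs $(b,b-\gamma)$ with $(\gamma,b)=1$ and
$(\gamma,a)=0$, and there are at most $\delta(b)-\delta(a,b)$ such
roots. Therefore
\be
|Y_a|\,(|Y_a|-275)\leqslant\sum_{b\in Y_a}
\bigl(50\,\delta(b)-125\,\delta(a,b)\bigr).
\label{Y}
\ee

We sum this over $a\in X$. Let $\bar\delta\leqslant5$ be the mean of
$\delta$, and let $n_\gamma$ be the number of $a\in X$ with
$(\gamma,a)=1$, so that $\sum_\gamma n_\gamma=\xi\bar\delta$. Given such
$\gamma$ and $a$, at most 10 of the $n_\gamma$ vectors $b$ with
$(\gamma,b)=1$ lie outside $Y_a$: they are $a$, at most four vectors
$a-\gamma'$ with $\gamma'\neq\gamma$ a root, and the images of these
under $b\mapsto\gamma-b$. By Cauchy--Schwarz,
$$
\sum_{a}\sum_{b\in Y_a}\delta(a,b)\geqslant\sum_\gamma
n_\gamma(n_\gamma-10)\geqslant\frac{\xi^2\bar\delta^2}{\nu}-50\xi.
$$
Also $\sum_a\sum_{b\in Y_a}\delta(b)\leqslant\xi^2\bar\delta/2$, and
$|Y_a|\geqslant\xi/2-6$. So (\ref{Y}) yields
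$$
\Bigl(\frac\xi2-6\Bigr)\Bigl(\frac\xi2-281\Bigr)\leqslant
\xi\Bigl(25\bar\delta-\frac{125\,\bar\delta^2}{\nu}\Bigr)+6250.
$$
Divide by $\xi$, and use $\xi\geqslant784+2\nu$ from (\ref{xi}). The
result is
$$
46.5<25\bar\delta-\frac{125\,\bar\delta^2}{\nu}-\frac{\nu}{2}
\leqslant(25-\sqrt{250}\,)\,\bar\delta<46,
$$
a contradiction.~~QED

\vspace*{1ex}

{\bf Corollary.} {\sl We have $N_2=46$, and
$23k\leqslant N_k\leqslant73k/3$ for every $k\geqslant0$. Every
integral lattice in $\R^n$ without vectors of norm~$1$ has a
characteristic vector of norm at most $49n/73$.}

{\sl Proof}\/: Rank and $\ell$ are additive, so it suffices to prove the
upper bounds for indecomposable lattices other than $\Z$. A unimodular
one of defect $k\leqslant2$ has $n\leqslant23k$, by \cite{E2} and
Theorem~2. For $k\geqslant3$, (\ref{24k}) gives
$n\leqslant24k+1\leqslant73k/3$. In both cases
$\ell=n-8k\leqslant49n/73$. For the others Theorem~1 gives
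$\ell\leqslant2n/3<49n/73$. Finally $O_{23}^k$ has rank $23k$ and
defect~$k$.~~QED

\vspace*{1ex}

The constant $49/73=0.671\ldots$ cannot be lowered beyond
$15/23=0.652\ldots$, and the first value of $N_k$ that we leave
undetermined satisfies $69\leqslant N_3\leqslant73$.

Two applications follow at once. Elkies \cite{E2} also asked for the
largest length $n_k$ of a self-dual binary code with no word of
weight~2 whose shadow has minimal weight at least $(n-8k)/2$. As
explained there, Construction~A turns such a code into a unimodular
lattice of defect at most $k$ with no vector of norm~1. This lattice
has $n$ orthogonal roots, each of which lies in one indecomposable
summand. A summand of rank $m$ thus has a sublattice of index
$2^{m/2}$, so $m$ is even. By (\ref{24k}) and the example of the shorter
Golay code, $22k\leqslant n_k\leqslant24k$. Secondly, suppose that an
integral homology 3-sphere $Y$ bounds a smooth negative definite
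4-manifold. Its intersection lattice, with the sign reversed, satisfies
$n-\ell\leqslant4d(Y)$, where $d(Y)$ is the correction term of
Ozsv\'ath and Szab\'o \cite[Thm.~9.6]{OS}. So this lattice is the sum
of a diagonal lattice and one of rank at most $73\,d(Y)/6$.

\vspace*{3ex}

\end{document}
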